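\documentclass[12pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Mesoscopic averages of $2d$ KPZ at all disorder strengths]
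{Mesoscopic averages of the two-dimensional KPZ equation at all disorder strengths and all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KPZ equation in dimension two, with noise mollified at scale $\eps$ and of strength $\beta/\sqrt{\log\eps^{-1}}$. For every $\beta>0$, including the supercritical regime, and uniformly over large times, we prove that the difference between the height and its local average is asymptotically Gaussian on mesoscopic scales up to the correlation length. As a function of the scale exponent, this difference converges to a time-changed Brownian motion. At the correlation length it satisfies a central limit theorem with variance $\log\log\eps^{-1}$. For every smaller exponent, the second order fluctuations are given by a Gaussian free field. This extends a theorem of Tao \cite{Tao}, which concerns $\beta<\sqrt{2\pi}$, one time and one scale.
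\end{abstract}

\maketitle

\section{Introduction and Main result}

\subsection{Main Result}
Let $\xi$ be a space-time white noise on $\R\times\R^2$. Let $\phi\in C_c^\infty(\R^2)$ be a symmetric probability density, and let $\xi_\eps$ be the spatial convolution of $\xi$ with $\eps^{-2}\phi(\cdot/\eps)$. We study the Cole--Hopf solution of
\begin{equation}\label{eq:kpz}
\partial_t h^\eps=\frac12\Delta h^\eps+\frac12|\nabla h^\eps|^2+\frac{\beta}{\sqrt{\log\eps^{-1}}}\,\xi_\eps-\frac{\beta^2\|\phi\|_{L^2}^2}{2\eps^2\log\eps^{-1}},\qquad h^\eps(0,\cdot)=h_0,
\end{equation}
through its local averages
\[
\fh^{\eps,\gamma}(t,x)=\frac1{|B(x,\eps^{1-\gamma})|}\int_{B(x,\eps^{1-\gamma})}h^\eps(t,y)\dd y .
\]
Tao \cite{Tao} found the limit in law of $\fh^{\eps,\gamma}(t,x)$ for $\beta<\sqrt{2\pi}$ and fixed $t$ and $\gamma$. We show that, once the average is compared with the height at the center of the ball, no upper bound on $\beta$ or $t$ is needed. Put
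\[
\gamma_c=\frac{2\pi}{\beta^2},\qquad v(\gamma)=\log\frac{2\pi}{2\pi-\beta^2\gamma}\quad(0\le\gamma<\gamma_c).
\]
We call $\eps^{1-\gamma_c}$ the \emph{correlation length}. Below, $\mathcal B$ is a standard one-dimensional Brownian motion.

\begin{theorem}\label{thm:main}
Let $\beta>0$ and $x\in\R^2$, and let $h_0$ be bounded and measurable. Let $(t_\eps)$ be any family of times with $t_0:=\inf_\eps t_\eps>0$, and set
\[
\fd^{\eps,\gamma}=h^\eps(t_\eps,x)-\fh^{\eps,\gamma}(t_\eps,x).
\]
The following hold as $\eps\to0$.
\begin{enumerate}
\item[(i)] For every $0<\bar\gamma<\min(1,\gamma_c)$,
\[
(\fd^{\eps,\gamma})_{0\le\gamma\le\bar\gamma}\xrightarrow{d}(\mathcal B_{v(\gamma)})_{0\le\gamma\le\bar\gamma}\qquad\text{in }C([0,\bar\gamma]).
\]
\item[(ii)] If $\beta\ge\sqrt{2\pi}$, $\gamma_\eps\le\gamma_c$ and $\gamma_\eps\to\gamma_c$, then
\[
\frac{\fd^{\eps,\gamma_\eps}}{\sqrt{v_\eps}}\xrightarrow{d}\mathcal N(0,1),\qquad\text{where}\quad v_\eps=-\log\Big(1-\frac{\gamma_\eps}{\gamma_c}+\frac1{\log\eps^{-1}}\Big).
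\]
In particular $\fd^{\eps,\gamma_c}/\sqrt{\log\log\eps^{-1}}\xrightarrow{d}\mathcal N(0,1)$.
\item[(iii)] If $\beta\ge\sqrt{2\pi}$ and $\gamma\ge\gamma_c$, then for every $\eta>0$,
\[
\limsup_{\eps\to0}\,\sup_{b\in\R}\,\Prob\Big(|\fd^{\eps,\gamma}-b|\le\eta\sqrt{\log\log\eps^{-1}}\Big)\le\eta .
\]
\end{enumerate}
\end{theorem}

Suppose that $\beta\ge\sqrt{2\pi}$. After passing to subsequences, parts (i) and (ii) cover every choice of radii between the mollification length and the correlation length. By part (iii), no deterministic centering makes $\fd^{\eps,\gamma}$ tight when $\gamma\ge\gamma_c$. The threshold $\gamma_c$ in part (i) is therefore sharp.

The fluctuations of the next order are seen by test functions of mean zero.

\begin{theorem}\label{thm:gff}
In the setting of Theorem~\ref{thm:main}, let $0<\gamma<\min(1,\gamma_c)$. For every $g\in C_c^\infty(\R^2)$ with $\int g=0$,
\[
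\sqrt{\log\eps^{-1}}\int h^\eps(t_\eps,x+\eps^{1-\gamma}y)g(y)\dd y\xrightarrow{d}
\mathcal N\Big(0,\ \frac{\beta^2}{2\pi-\beta^2\gamma}\iint g(y)g(y')\log\frac1{|y-y'|}\dd y\dd y'\Big).
\]
\end{theorem}

By linearity the convergence is joint in $g$. The limit is thus the whole-plane Gaussian free field modulo constants, with a variance that depends on the scale.

When $\beta\le\sqrt{2\pi}$ and the time is fixed, we also obtain the law of the average itself. Let $\rho_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $P_tf=\rho_t*f$. The deterministic KPZ equation is solved by $\bar h(t,\cdot)=\log P_te^{h_0}$.

\begin{corollary}\label{co:fixed}
Fix $t>0$ and $x\in\R^2$, and let $h_0$ be bounded and measurable.
\begin{enumerate}
\item[(a)] If $\beta<\sqrt{2\pi}$ and $0<\bar\gamma<1$, then in $C([0,\bar\gamma])$,
\[
\big(\fh^{\eps,\gamma}(t,x)\big)_\gamma\xrightarrow{d}\big(\bar h(t,x)-\tfrac12v(1)+\mathcal B_{v(1)}-\mathcal B_{v(\gamma)}\big)_\gamma .
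\]
Moreover $\fh^{\eps,1}(t,x)\to\pi^{-1}\int_{B(x,1)}\bar h(t,y)\dd y-\frac12v(1)$ in $L^2$.
\item[(b)] If $\beta=\sqrt{2\pi}$ and $0\le\gamma<1$, then
\[
\frac{\fh^{\eps,\gamma}(t,x)+\frac12\log\log\eps^{-1}}{\sqrt{\log\log\eps^{-1}}}\xrightarrow{d}\mathcal N(0,1).
\]
\end{enumerate}
\end{corollary}

Since $v(1)-v(\gamma)=\log\frac{2\pi-\beta^2\gamma}{2\pi-\beta^2}$, the one-dimensional marginals in (a) give \cite[Theorem~1.1]{Tao}, without the Lipschitz assumption made there.

\begin{remark}
Because $t_\eps$ is arbitrary, the convergence in both theorems is uniform over $t\ge t_0$. In particular one may let $t\to\infty$ first, along any sequence for which the laws converge, and let $\eps\to0$ afterwards. We do not identify a limit law beyond the correlation length, where we only prove the lower bound (iii).
\end{remark}

\subsection{Context}
Caravenna, Sun and Zygouras \cite{CSZ17} discovered the phase transition of \eqref{eq:kpz} at $\beta=\sqrt{2\pi}$. Below this value, the macroscopic fluctuations are tight \cite{ChD} and of Edwards--Wilkinson type \cite{CSZ20,Gu,NN}. Local averages were studied in \cite{Tao}, following work of Chatterjee \cite{Cha} in dimensions $d\ge3$. We will use the following known facts.

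\begin{theorem}\label{thm:known}
Let $h_0=0$, and fix $t>0$ and $g\in C_c^\infty(\R^2)$.
\begin{enumerate}
\item[(a)] \cite[Theorem 2.15]{CSZ17} If $\beta<\sqrt{2\pi}$, then $h^\eps(t,0)\xrightarrow{d}\mathcal N(-\frac12v(1),v(1))$.
\item[(b)] \cite{CSZ20} If $\beta<\sqrt{2\pi}$, then
\[
\frac{\sqrt{\log\eps^{-1}}}{\beta}\int\big(h^\eps(t,y)-\E h^\eps(t,y)\big)g(y)\dd y\xrightarrow{d}\mathcal N\Big(0,\frac{2\pi}{2\pi-\beta^2}\int_0^t\|P_\tau g\|_{L^2}^2\dd\tau\Big).
\]
\item[(c)] \cite{BC98,CSZ19} If $\beta=\sqrt{2\pi}$, then $\int e^{h^\eps(t,y)}g(y)\dd y$ is bounded in $L^2$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

Part (c) is needed only for Corollary~\ref{co:fixed}(b).

Much is now known at and just below the critical point. Gaussian and log-normal limits for quasi-critical polymers were proved in \cite{CCR,CSZ25}. In the critical window, polymer partition functions converge to the stochastic heat flow \cite{CSZ23}. Gu and Tsai \cite{GT} proved a central limit theorem with $\log\log$ variance for the logarithm of its small-scale averages.

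The closest work to ours is that of Berger et al.\ \cite{KPZ26}. They construct the critical 2D KPZ process as the limit of centered log-partition functions of Gaussian lattice polymers. They show that the centering is $-\frac12\log\log N+O(1)$, and they prove a $\log\log$ central limit theorem for shrinking averages of the limit. Corollary~\ref{co:fixed}(b) and Proposition~\ref{pr:critflat} should be seen as counterparts of these results for the mollified equation.

In all these limit theorems, the time is at most a constant multiple of the squared correlation length. For $\beta>\sqrt{2\pi}$ it exceeds that scale by a power of $\eps^{-1}$, and the second moment of $e^{h^\eps}$ is of no use. The results known to us in that regime concern the free energy, local extinction and superdiffusive spatial scales \cite{BCT,BN}. To our knowledge, Theorems~\ref{thm:main} and~\ref{thm:gff} give the first non-degenerate limit laws for \eqref{eq:kpz} with $\beta>\sqrt{2\pi}$, and the first that are uniform in time. Behavior of this kind below an exponentially large crossover length is predicted by renormalization group arguments \cite{NT}.

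\subsection{Sketch of proof}
By translating $h_0$, we take $x=0$. We work in microscopic variables:
\[
\lambda=\frac{\beta}{\sqrt{\log\eps^{-1}}},\qquad T=\eps^{-2}t_\eps,\qquad h(t,x)=h^\eps(\eps^2t,\eps x),\qquad u=e^h .
\]
Then $\partial_tu=\frac12\Delta u+\lambda u\,\xi_1$ for a rescaled white noise, which we again call $\xi$. Let $\F_t$ be generated by the noise up to time $t$, and let $V=\phi*\phi$. Define
\[
W(t,x;t',y)=\EE\exp\Big(\lambda\int_{t'}^t\!\int\phi(B_\tau-z)\xi(\tau,z)\dd z\dd\tau-\frac{\lambda^2}2V(0)(t-t')\Big),
\]
where $\EE$ averages over a Brownian bridge with $B_{t'}=y$ and $B_t=x$. These weights have mean one and are independent of $\F_{t'}$. The Feynman--Kac formula \cite{BC95} reads
\begin{equation}\label{eq:fk}
u(t,x)=\int\rho_{t-t'}(x-y)W(t,x;t',y)u(t',y)\dd y .
\end{equation}

The solution started from the constant $1$ at time $T-s$ takes at time $T$ the value
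\[
Z_s(x)=\int\rho_s(x-y)W(T,x;T-s,y)\dd y .
\]
It is stationary in $x$ and a continuous martingale in $s$. Hence $F(s)=\E\log Z_s(x)$ is \emph{nonincreasing}. We write $X_s=\log Z_s-F(s)$. By scaling, for $r=\eps^{-\gamma}$ and $\gamma,K>0$,
\begin{equation}\label{eq:scaling}
\log Z_{Kr^2}(r\,\cdot)\ \text{ has the law of }\ h^{\eps}(K,\cdot)\ \text{ with $(\eps,\beta,h_0)$ replaced by }(\eps^\gamma,\beta\sqrt\gamma,0).
\end{equation}
This is a subcritical solution whenever $\gamma<\gamma_c$. The past before time $T-s$ enters through
\[
U_s=P_su(T-s,\cdot),\qquad H_s=\log U_s,\qquad\mu_{s,x}(\mathrm dy)=\frac{\rho_s(x-y)u(T-s,y)}{U_s(x)}\dd y .
\]
We define an error term $e_s$ by
\begin{equation}\label{eq:decomp}
h(T,x)=H_s(x)+\log Z_s(x)+e_s(x).
\end{equation}

Decompositions of this type appear in \cite{CSZ17,CSZ20,Tao,CoD,GT,KPZ26}. The difficulty here is that $H_s$ is a supercritical object, whose law we cannot describe. We will show that it is nevertheless almost constant on the scale $\sqrt s$, and that $e_s$ is small.

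To do so, we condition on $\F_{T-S}$, where $S\gg s$ is still a subcritical time. The solution is then a mixture of point-to-point partition functions of length $S$. Its local behavior is universal unless the mixing measure $\mu_{S,x}$ sits far from $x$, as it would on a steep slope. Steep slopes are excluded by the monotonicity of $F$, because a surface that is rough on the scale $\sqrt S$ would gain mean height during the next $2S$ units of time. This is a multiscale version of the use of the mean height to bound $\E|\nabla h|^2$ in the construction of stationary Burgers solutions \cite{DGR,Dun}.

At the correlation length we run the same argument with matching upper and lower bounds on the mean. There we rely on a Gaussian convexity theorem of Chen \cite{Chen}, whose relevance to polymers was observed by Liu and Xie \cite{LX}.

\section{Moment bounds}
Throughout, $\eps$ is small, $\|\cdot\|_p$ is the $L^p(\Omega)$ norm, and $\av{f}_r$ is the average of $f$ over $B(0,r)$. Constants may depend on $\phi$, $\beta$, $t_0$, $\|h_0\|_\infty$ and fixed exponents, but never on $\eps$ or $T$. Set
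\[
R(s)=\lambda^2\int_0^s\min\Big(\|V\|_\infty,\frac1{4\pi\tau}\Big)\dd\tau,\qquad\kappa(s)=\frac1{1-R(s)}\quad\text{when }R(s)<1 .
\]
The integrand bounds $\|\rho_{2\tau}*V\|_\infty$, and $R(K\eps^{-2\gamma})\to\gamma/\gamma_c$ for every fixed $K>0$.

\subsection{Second moments}
Let $b$ be the bridge from $z$ to $0$ in time $s$ of the Brownian motion with transition density $\rho_{2\tau}$, and let
\[
M_s(z)=\EE\exp\Big(\lambda^2\int_0^sV(b_\tau)\dd\tau\Big).
\]
Consider two weights $W$ on the same time interval of length $s$, which share one endpoint and whose other endpoints differ by $z$. The expectation of their product is $M_s(z)$. The next lemma refines standard bounds (see for instance \cite{NN}).

\begin{lemma}\label{le:second}
Let $R(s)<1$, $\kappa=\kappa(s)$ and $0\le s'\le s$. Then
\begin{gather}
M_s(z)\le\kappa\Big(1+\kappa\lambda^2\int_0^s(\rho_{2\tau}*V)\big((1-\tau/s)z\big)\dd\tau\Big)\le\kappa^2,\label{eq:M}\\
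\E Z_s(x)^2\le\kappa,\qquad\E\big(Z_s(x)-Z_{s'}(x)\big)^2\le\kappa^2\big(R(s)-R(s')\big).\label{eq:Z2}
\end{gather}
\end{lemma}

\begin{proof}
Let $D$ start at $0$ with transition density $\rho_{2\tau}$, and let $f$ be a deterministic path. Expand the exponential and integrate out the collisions, starting from the last. Each one contributes at most $R(s)$, so
\[
J(f):=\EE\, e^{\lambda^2\int_0^sV(D_\tau+f(\tau))\dd\tau}\le1+\kappa\lambda^2\int_0^s(\rho_{2\tau}*V)(f(\tau))\dd\tau\le\kappa .
\]
In particular $\E Z_s^2=J(0)\le\kappa$.

Now write $b$ as a bridge from $0$ to $0$ plus $f(\tau)=(1-\tau/s)z$. The $n$-th term in the expansion of $M_s(z)$ contains heat kernels $\rho_{2\tau_0},\dots,\rho_{2\tau_n}$ with $\sum_i\tau_i=s$, and the prefactor $1/\rho_{2s}(0)=\sum_i4\pi\tau_i$. In the $i$-th summand we use $4\pi\tau_i\rho_{2\tau_i}\le1$. This cuts the chain into two free chains, with $i$ and $n-i$ collisions, issued from the two ends. We drop the time ordering between the two chains and sum over $i$ and $n$. The result is $M_s(z)\le J(f)J(f(s-\cdot))$, which gives \eqref{eq:M}. Finally,
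\[
\E(Z_s-Z_{s'})^2=\E Z_s^2-\E Z_{s'}^2=\lambda^2\int_{s'}^s\!\int\rho_{2\tau}(z)V(z)M_\tau(z)\dd z\dd\tau,
\]
and $M_\tau\le\kappa^2$.
\end{proof}

As a function of one endpoint, $W$ has covariance dominated by that of a free field. For complex $f\in L^1(\R^2)$, let $\hat f(k)=\int e^{-ik\cdot z}f(z)\dd z$ and
\[
\|f\|_*^2=\int_0^\infty\|P_\tau f\|_{L^2}^2\dd\tau=\frac1{(2\pi)^2}\int\frac{|\hat f(k)|^2}{|k|^2}\dd k .
\]

\begin{lemma}\label{le:gff}
Let $R(s)<1$, and let $w(z)$ be either $W(t,z;t-s,y)$ or $W(t,x;t-s,z)$. If $\int f=0$, then $\|\int fw\|_2\le\kappa(s)\lambda\|f\|_*$.
\end{lemma}

\begin{proof}
We have $\E|\int fw|^2=\iint f(z_1)\overline{f(z_2)}\,(M_s(z_1-z_2)-1)\dd z_1\dd z_2$. Write $\alpha=1-\tau/s$. The density of $b_\tau$ at $z'$ is $\rho_{2\alpha\tau}(z'-\alpha z)=\alpha^{-2}\rho_{2\tau/\alpha}(z-z'/\alpha)$. Decomposing at the first collision gives
\[
M_s(z)-1=\lambda^2\int_0^s\!\int\rho_{2\tau/\alpha}(z-z'/\alpha)\,V(z')M_{s-\tau}(z')\dd z'\,\frac{\mathrm d\tau}{\alpha^2}.
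\]
For every $c\in\R^2$, the Cauchy--Schwarz inequality yields
\[
\Big|\iint f(z_1)\overline{f(z_2)}\rho_{2\tau'}(z_1-z_2-c)\dd z_1\dd z_2\Big|\le\|P_{\tau'}f\|_{L^2}^2 .
\]
Also $\int VM_{s-\tau}\le\kappa(s)^2$. We conclude by substituting $\tau'=\tau/\alpha$, for which $\mathrm d\tau'=\alpha^{-2}\mathrm d\tau$.
\end{proof}

\subsection{Higher moments}
We call $S=S_\eps$ \emph{subcritical} if $R(2S)\le a$ for a constant $a<1$. In that case we fix exponents $2<q<p$ with $(p-1)a<1$, and we let constants depend on $a,p,q$. As in \cite{CSZ20,Tao}, moments of order $p$ come from hypercontractivity.

\begin{lemma}\label{le:higher}
Let $S$ be subcritical and $0\le s'\le s\le S$. With $w$ and $f$ as in Lemma~\ref{le:gff},
\[
\|w(z)\|_p\le C,\qquad\Big\|\int fw\Big\|_p\le C\lambda\|f\|_*,\qquad\|Z_s(x)-Z_{s'}(x)\|_p\le C\lambda\sqrt{\log\tfrac{1+s}{1+s'}} .
\]
\end{lemma}

\begin{proof}
By Mehler's formula, the Ornstein--Uhlenbeck operator with correlation $(p-1)^{-1/2}$ maps the weight $W$ with coupling $\lambda\sqrt{p-1}$ to the weight with coupling $\lambda$. By Nelson's theorem, this operator is a contraction from $L^2$ to $L^p$. All three variables are linear in the weights. It remains to apply Lemmas~\ref{le:second} and~\ref{le:gff} with coupling $\lambda\sqrt{p-1}$.
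\end{proof}

\subsection{Negative moments}
We call $Z$ a \emph{partition function} if it is an average of the variables $\exp(\xi(\psi)-\frac12\|\psi\|_{L^2}^2)$ with respect to a deterministic probability measure on a bounded set of functions $\psi\in L^2(\R^3)$. The following application of \cite{Chen} is due, for lattice polymers, to Liu and Xie \cite{LX}.

\begin{lemma}\label{le:neg}
Let $Z$ be a partition function and $\sigma^2=\log\E Z^2$. Then
\begin{gather}
\E\log Z\ge-\tfrac12\sigma^2,\qquad\log\E Z^{-m}\le\tfrac12m(m+1)\sigma^2\quad(m>0),\label{eq:neg}\\
-\tfrac12m(1-m)\sigma^2\le\log\E Z^m\le m(1-m)\,\E\log Z\quad(0<m<1).\label{eq:frac}
\end{gather}
\end{lemma}

\begin{proof}
Let $G$ be a standard Gaussian vector in $\R^n$, and let $f$ be convex and Lipschitz. Chen's theorem \cite{Chen} states that $m\mapsto m^{-1}\log\E e^{mf(G)}$, extended by $\E f(G)$ at $m=0$, is convex on $\R$.

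Condition $Z$ on the first $n$ coordinates of $\xi$ in an orthonormal basis. The logarithm of this conditional expectation is a convex Lipschitz function of those coordinates. By Jensen's inequality $Z$ has finite moments of all real orders, so we may let $n\to\infty$. Thus $\Phi(m)=m^{-1}\log\E Z^m$ is convex, with $\Phi(0)=\E\log Z$, $\Phi(1)=0$ and $\Phi(2)=\sigma^2/2$. It follows that $\Phi(m)\ge(m-1)\sigma^2/2$ for $m\le1$, and that $\Phi(m)\le(1-m)\Phi(0)$ for $0\le m\le1$.
\end{proof}

In particular, if $S$ is subcritical, all averages of weights $W$ of length at most $2S$ have uniformly bounded negative moments of every order.

We record another consequence. Let $Z$ be the partition function of a Brownian motion started at $x$, and let $\nu$ be the law of its position after time $s$ under the polymer measure. Since
\begin{equation}\label{eq:tilt}
\rho_s(z)e^{|z|^2/4s}=2\rho_{2s}(z),
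\end{equation}
the variable $Z\int e^{|z-x|^2/4s}\nu(\mathrm dz)$ has mean $2$. By Jensen's inequality and \eqref{eq:neg},
\begin{equation}\label{eq:spread}
\E\log\int e^{|z-x|^2/4s}\nu(\mathrm dz)\le\log2+\tfrac12\log\E Z^2 .
\end{equation}

To pass to logarithms we use, for $y,y'>0$,
\begin{equation}\label{eq:log}
\Big|\log\frac y{y'}\Big|\le|y-y'|\Big(\frac1y+\frac1{y'}\Big),\qquad\Big|\log\frac y{y'}\Big|^2\le16|y-y'|^{1/2}\Big(\frac1{\sqrt y}+\frac1{\sqrt{y'}}\Big).
\end{equation}

\begin{corollary}\label{co:log}
If $s\ge1$ and $R(s)<1$, then
\begin{equation}\label{eq:lln}
\|\av{X_s}_r\|_2^2\le C\kappa(s)^{1/2}s/r^2 .
\end{equation}
If $S$ is subcritical and $0\le s'\le s\le S$, then every moment of $\log Z_s(x)$ is bounded, and
\begin{gather}
\|\log Z_s(x)-\log Z_{s'}(x)\|_q\le C\lambda\sqrt{\log\tfrac{1+s}{1+s'}},\label{eq:incr}\\
\|\av{X_s}_r\|_q\le C_K\lambda\sqrt{\log\lambda^{-1}}\qquad\text{whenever }s\le Kr^2.\label{eq:avg}
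\end{gather}
\end{corollary}

\begin{proof}
Write $\kappa=\kappa(s)$. For \eqref{eq:lln} it is enough to show that
\begin{equation}\label{eq:cov}
|\Cov(X_s(0),X_s(x))|\le C\kappa^{1/2}e^{-c|x|^2/s}.
\end{equation}
For $y\in\{0,x\}$, let $\tilde Z(y)$ be the conditional expectation of $Z_s(y)$ given the noise in $\R\times B(y,|x|/2)$. These two variables are independent, and $\E\tilde Z(y)^{-1}\le\E Z_s(y)^{-1}\le\kappa$. By the second inequality in \eqref{eq:log}, both $\log Z_s(y)$ and $\log\tilde Z(y)$ have second moment at most $C\kappa^{1/2}$. This proves \eqref{eq:cov} for bounded $|x|$.

We may therefore assume that $\phi$ is supported in $B(0,|x|/4)$. Paths that stay in $B(y,|x|/4)$ then contribute equally to $Z_s(y)$ and $\tilde Z(y)$, so $\E|Z_s(y)-\tilde Z(y)|\le Ce^{-c|x|^2/s}$. By \eqref{eq:log} and Cauchy--Schwarz,
\[
\|\log Z_s(y)-\log\tilde Z(y)\|_2^2\le C\kappa^{1/2}e^{-c|x|^2/2s},
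\]
and \eqref{eq:cov} follows with a smaller $c$.

The moment bound and \eqref{eq:incr} follow from Lemmas~\ref{le:higher} and~\ref{le:neg}, the first inequality in \eqref{eq:log}, and H\"older's inequality. For \eqref{eq:avg}, the bound \eqref{eq:incr} allows us to replace $s$ by $s'=\lambda^{2q}s$. If $s'<1$, then $\|X_{s'}(x)\|_q\le C\lambda$. Otherwise, by \eqref{eq:lln}, the variable $Y=\av{X_{s'}}_r$ satisfies $\E|Y|^q\le\|Y\|_2\|Y\|_{2q-2}^{q-1}\le C_K\lambda^q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
The theorem follows from four propositions, which are proved afterwards. The first two give part (i).

\begin{proposition}\label{pr:decomp}
Let $S$ be subcritical, $T\ge S$ and $0<s\le S/2$. There are nonnegative random fields $Y,Y'$ with $\sup_x(\|Y(x)\|_q+\|Y'(x)\|_2)\le C$ such that
\[
\lambda^{-1}|e_s(x)|+\sqrt s\,|\nabla H_s(x)|\le\lambda Y(x)+\sqrt{s/S}\;Y'(x).
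\]
\end{proposition}

\begin{proposition}\label{pr:flat}
Let $0<\bar\gamma<\gamma_c$. Then $(X_{\eps^{-2\gamma}}(0))_\gamma\xrightarrow{d}(\mathcal B_{v(\gamma)})_\gamma$ in $C([0,\bar\gamma])$, and $F(\eps^{-2\gamma})\to-\frac12v(\gamma)$ for $0\le\gamma\le\bar\gamma$.
\end{proposition}

For the other two, we place ourselves in the setting of part (ii) and put
\begin{equation}\label{eq:par}
\begin{gathered}
\Lambda=\frac{4\pi}{\lambda^2},\qquad\ell=\log\Lambda,\qquad r=\eps^{-\gamma_\eps},\qquad S=c_1r^2,\qquad s=S\Lambda^{-16},\\
\theta=\Lambda-4\pi\|V\|_\infty-\log(4S),\qquad\sv=\log(\Lambda/\theta).
\end{gathered}
\end{equation}
Since $r^2\le e^\Lambda\le\eps^{-2}$, we can fix $c_1\in(0,1)$ so small that $4S\le T$ and $\theta\ge1$. Note that $\theta=\Lambda(1-\gamma_\eps/\gamma_c)+\text{const}$. Hence $\sv=v_\eps+O(1)\to\infty$, and $\sv\le\ell$. We also have
\begin{equation}\label{eq:par2}
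\kappa(4S\Lambda^{-j})\le\frac{\Lambda}{\theta+j\ell}\quad(j\ge0,\ S\Lambda^{-j}\ge1),\qquad\log\Big(1+\frac\ell\theta\Big)\le C\log\sv .
\end{equation}
The first bound holds because $R(t)\le(\log t+4\pi\|V\|_\infty)/\Lambda$ for $t\ge1$. The second holds because $\theta<\ell$ forces $\sv\ge\ell-\log\ell$.

\begin{proposition}\label{pr:critflat}
With the parameters \eqref{eq:par}, we have $F(s)=-\frac12\sv+O(\log\sv)$ and $X_s(0)/\sqrt{\sv}\xrightarrow{d}\mathcal N(0,1)$.
\end{proposition}

\begin{proposition}\label{pr:critdecomp}
With the parameters \eqref{eq:par}, let $A=\log P_{2S}u(T-S,\cdot)$. Then
\[
\E\,|h(T,x)-A(x')-\log Z_s(x)|\le C\log\sv\qquad\text{whenever }|x-x'|\le r .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Choose $\bar\gamma<\gamma_1<\min(1,\gamma_c)$ and set $S=\eps^{-2\gamma_1}$. Then $S$ is subcritical and $S\le T$. The number $\delta=\eps^{\gamma_1-\bar\gamma}$ is eventually smaller than any given power of $\lambda$.

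Let $\omega=\lambda^{(q-2)/2}$, $1\le r\le\eps^{-\bar\gamma}$ and $s=r^2$. For all $r'\in[r,(1+\omega)r]$, \eqref{eq:decomp} and Cauchy--Schwarz give
\begin{equation}\label{eq:grid}
|h(T,0)-\av{h(T,\cdot)}_{r'}-X_s(0)|\le2N_r+|\av{X_s}_r|+C\sqrt\omega\,\av{X_s^2}_{2r}^{1/2},
\end{equation}
where
\[
N_r=|e_s(0)|+\big\langle(|e_s|+|H_s-H_s(0)|)^2\big\rangle_{2r}^{1/2}.
\]
For $|x|\le2r$ we have $|H_s(x)-H_s(0)|\le2\int_0^1\sqrt s\,|\nabla H_s(\alpha x)|\dd\alpha$. By Proposition~\ref{pr:decomp} and Minkowski's inequality, $N_r\le\lambda N'+\delta N''$ with $\|N'\|_q+\|N''\|_2\le C$. The second term in \eqref{eq:grid} is controlled by \eqref{eq:avg}. In the third term, $\av{X_s^2}_{2r}$ has bounded moments of all orders. The right side of \eqref{eq:grid} therefore exceeds a given $\eta>0$ with probability at most $C_\eta\lambda^q(\log\lambda^{-1})^{q/2}$.

Take a union bound over the radii $r=(1+\omega)^j\le\eps^{-\bar\gamma}$, $j\ge0$. There are at most $C\lambda^{-2}\omega^{-1}$ of them, so the total probability tends to zero. The process in Proposition~\ref{pr:flat} is tight in $C([0,\bar\gamma])$, so its oscillation between consecutive grid points vanishes in probability. We obtain
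\begin{equation}\label{eq:unif}
\sup_{0\le\gamma\le\bar\gamma}|\fd^{\eps,\gamma}-X_{\eps^{-2\gamma}}(0)|\to0\quad\text{in probability}.
\end{equation}
Part (i) now follows from Proposition~\ref{pr:flat}.

(ii) Proposition~\ref{pr:critdecomp} with $x'=0$ gives $\|\fd^{\eps,\gamma_\eps}-X_s(0)+\av{X_s}_r\|_1\le C\log\sv$. By \eqref{eq:lln}, $\av{X_s}_r\to0$ in $L^2$. Apply Proposition~\ref{pr:critflat}.

(iii) Take $\gamma_\eps=\gamma_c$ in \eqref{eq:par}, so that $\sv=\log\log\eps^{-1}+O(1)$, and let $r'=\eps^{-\gamma}\ge r$. Proposition~\ref{pr:critdecomp} with $x'=x$, together with \eqref{eq:lln}, gives
\[
\big\|\fd^{\eps,\gamma}-X_s(0)-\big(A(0)-\av{A}_{r'}\big)\big\|_1\le C\log\sv .
\]
The field $A$ is independent of $X_s(0)$. Condition on $A$ and use Proposition~\ref{pr:critflat}. The $\limsup$ in (iii) is then at most $2\eta/\sqrt{2\pi}\le\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:decomp}}
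The only information about the distant past that we need is a bound on
\[
\Theta(x)=1+S^{-1/2}\int|y-x|\,\mu_{S,x}(\mathrm dy).
\]

\begin{lemma}\label{le:apriori}
If $S$ is subcritical, then $\E\,\Theta(x)^2\le C$ for all $T\ge S$ and $x\in\R^2$.
\end{lemma}

\begin{proof}
Let $t=T-S$. By Jensen's inequality and \eqref{eq:tilt},
\begin{equation}\label{eq:ap}
\frac1{4S}\int|y-x|^2\mu_{S,x}(\mathrm dy)\le\log2+\log P_{2S}u(t,\cdot)(x)-\log P_Su(t,\cdot)(x).
\end{equation}
By \eqref{eq:fk}, replacing $h_0$ by $0$ changes the right side by at most $2\|h_0\|_\infty$. So we assume $h_0=0$, and then $\E h(t,y)=F(t)$ for all $y$. Jensen's inequality gives
\[
\E\log P_Su(t,\cdot)(x)\ge F(t).
\]
On the other hand, by \eqref{eq:fk},
\[
u(t+2S,x)=P_{2S}u(t,\cdot)(x)\int W(t+2S,x;t,y)\,\mu(\mathrm dy)
\]
for an $\F_t$-measurable probability measure $\mu$. Take logarithms, and apply \eqref{eq:neg} and \eqref{eq:M} conditionally on $\F_t$. Since $F$ is nonincreasing,
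\[
\E\log P_{2S}u(t,\cdot)(x)\le F(t+2S)+\log\kappa(2S)\le F(t)+C .
\]
The finite quantity $F(t)$ cancels when we take expectations in \eqref{eq:ap}.
\end{proof}

Next we describe the solution given $\F_{T-S}$. For $0<s\le S/2$, let
\[
\sigma=s(1-s/S),\qquad n_y(z)=\rho_\sigma(z-sy/S),\qquad w_y(z)=W(T-s,z;T-S,y).
\]
Since $\rho_s(z)\rho_{S-s}(z-y)=\rho_S(y)n_y(z)$, formula \eqref{eq:fk} gives, for any $S\le T$,
\begin{equation}\label{eq:mix}
\frac{U_s(0)}{U_S(0)}\,\mu_{s,0}(\mathrm dz)=\Big(\int n_y(z)w_y(z)\,\mu_{S,0}(\mathrm dy)\Big)\dd z .
\end{equation}
This leads to the following estimate, which is proved in Appendix~\ref{ap:cond}.

\begin{lemma}\label{le:cond}
In the setting of Proposition~\ref{pr:decomp}, let $G(x)=\lambda^{-1}|e_s(x)|+\sqrt s\,|\nabla H_s(x)|$. Then
\[
\E\big[G(x)^q\,\big|\,\F_{T-S}\big]^{1/q}\le C\big(\lambda+\sqrt{s/S}\;\Theta(x)\big).
\]
\end{lemma}

Set $Y=G/(\lambda+\sqrt{s/S}\,\Theta)$ and $Y'=\Theta Y$. As $\Theta$ is $\F_{T-S}$-measurable, the two lemmas give $\|Y(x)\|_q\le C$ and $\E Y'(x)^2\le C\,\E\Theta(x)^2\le C$. This proves Proposition~\ref{pr:decomp}.\qed

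\subsection{Proof of Proposition~\ref{pr:flat}}
The Brownian structure in the scale exponent is familiar from \cite{DG,CoD}. We include a short proof of the form we need.

Let $s(\gamma)=\eps^{-2\gamma}$, and evaluate all fields at $0$. By \eqref{eq:incr}, $\log Z_{s(0)}\to0$ in $L^q$ and $\|X_{s(\gamma)}-X_{s(\gamma')}\|_q\le C|\gamma-\gamma'|^{1/2}$. Since $q>2$, Kolmogorov's criterion gives tightness. By \eqref{eq:scaling} and Theorem~\ref{thm:known}(a), $\log Z_{s(\gamma)}\xrightarrow{d}\mathcal N(-\frac12v(\gamma),v(\gamma))$. The means converge by uniform integrability.

Let $\gamma<\gamma'$. Apply Proposition~\ref{pr:decomp} to the solution started from $1$ at time $T-s(\gamma')$, with $S=s(\gamma')$ and $s=s(\gamma)$. It shows that $\log Z_{s(\gamma')}-\log Z_{s(\gamma)}$ is within $C\lambda$ in $L^2$ of a function of the noise in $[T-s(\gamma'),T-s(\gamma)]$. Every subsequential limit of $(X_{s(\gamma)})_\gamma$ thus has independent increments and marginals $\mathcal N(0,v(\gamma))$. This determines its law.\qed

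\subsection{Proof of Proposition~\ref{pr:critflat}}
By \eqref{eq:Z2} and \eqref{eq:par2} we have $\log\E Z_s(0)^2\le\sv$. Hence $F(s)\ge-\sv/2$ by \eqref{eq:neg}.

For the upper bound we cut time into geometric blocks, in the spirit of \cite{CoD,GT}. Let $J=\lfloor\Lambda/2\ell\rfloor$, and put
\[
s_j=S\Lambda^{-j},\qquad I_j=[T-s_j,\,T-2s_{j+1}],\qquad\theta_j=\theta+j\ell,\qquad\delta_j=\ell/\theta_j\le1/j .
\]
Note that $s_{16}=s$. Also $s_{J+1}\ge e^{\Lambda/3}$, because $\log S\sim\Lambda$. For $16\le j\le J$, let $Q_j$ be the conditional expectation of $Z_s(0)$ given the noise at times in $I_j\cup\dots\cup I_J$, and let $Q_{J+1}=1$. Thus $Q_j$ is the partition function in which all other noise is switched off. The next lemma is proved in Appendix~\ref{ap:block}.

\begin{lemma}\label{le:block}
For $16\le j\le J$, the centered variable $\zeta_j=Q_j/Q_{j+1}-1$ satisfies
\[
\E\zeta_j^2\ge\delta_j\Big(1-C\frac{\log\ell}\ell\Big)-C\delta_j^2,\qquad\E\zeta_j^3\le C\delta_j^2 .
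\]
\end{lemma}

We use Jensen's inequality and the bound $\log(1+\zeta)\le\zeta-\zeta^2/2+\zeta^3/3$, valid for all $\zeta>-1$. Since $\sum_j\delta_j^2\le C$,
\[
F(s)\le\E\log Q_{16}=\sum_{j=16}^J\E\log(1+\zeta_j)\le-\frac12\Big(1-C\frac{\log\ell}\ell\Big)\sum_{j=16}^J\delta_j+C .
\]
By comparison with an integral and \eqref{eq:par2},
\[
\sum_{j=16}^J\delta_j\ge\log\frac{\Lambda/2}{\theta+16\ell}\ge\sv-C\log\sv .
\]
Moreover $\sv\,\ell^{-1}\log\ell\le\log\sv$, since $e\le\sv\le\ell$. Hence $F(s)\le-\sv/2+C\log\sv$.

Now let $\chi=(\log Z_s(0)+\sv/2)/\sqrt{\sv}$ and fix $b>0$. By \eqref{eq:frac} with $m=b/\sqrt{\sv}$, we have $\E e^{b\chi}\to e^{b^2/2}$. By \eqref{eq:neg}, $\E e^{-b\chi}\le e^{b^2/2}$. So $\chi$ is tight, and every subsequential limit has an entire moment generating function that equals $e^{b^2/2}$ for $b>0$. The limit is therefore $\mathcal N(0,1)$. Finally, $\chi-X_s(0)/\sqrt{\sv}\to0$.\qed

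\subsection{Proof of Proposition~\ref{pr:critdecomp}}
As in Lemma~\ref{le:apriori}, we may take $h_0=0$, and then $x'=0$. Let $D=h(T,x)-A(0)-\log Z_s(x)$, where $|x|\le r$. Since $\E|D|=2\E D^+-\E D$, it suffices to show that $\E D^+\le C$ and $\E D\ge-C\log\sv$.

\emph{The positive part.} Let $\nu(\mathrm dz)=\rho_s(x-z)W(T,x;T-s,z)\dd z/Z_s(x)$, so that
\[
e^D=e^{-A(0)}\int u(T-s,z)\,\nu(\mathrm dz).
\]
Averaging over the noise in $[T-S,T-s]$ replaces $u(T-s,\cdot)$ by $P_{S-s}u(T-S,\cdot)$. The ratio $\rho_{S+s}(z)\rho_{S-s}(z-y)/\rho_{2S}(y)$ is a Gaussian density in $z$ with variance $(S^2-s^2)/2S$. Consequently
\[
\rho_{S-s}(z-y)\le4\rho_{2S}(y)e^{|z|^2/2S}\le C\rho_{2S}(y)e^{|z-x|^2/S}.
\]
The average of $e^D$ over that part of the noise is thus at most
\[
C\int e^{|z-x|^2/S}\nu(\mathrm dz)\le C\Big(\int e^{|z-x|^2/4s}\nu(\mathrm dz)\Big)^{4s/S}.
\]
By Jensen's inequality and \eqref{eq:spread},
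\[
\E D^+\le\E\log(1+e^D)\le C+\frac{4s}S\Big(\log2+\frac\ell2\Big)\le C .
\]

\emph{The mean.} Let $\mu(\mathrm dy)=e^{-A(0)}\rho_{2S}(y)u(T-S,y)\dd y$. We use the monotonicity of $F$, then \eqref{eq:fk}, and then \eqref{eq:neg} conditionally on $\F_{T-S}$:
\begin{equation}\label{eq:cost}
\begin{aligned}
F(T)-\E A(0)&\ge F(T+S)-\E A(0)=\E\log\int W(T+S,0;T-S,y)\,\mu(\mathrm dy)\\
&\ge-\frac12\,\E\log\iint M_{2S}(y-y')\,\mu(\mathrm dy)\mu(\mathrm dy').
\end{aligned}
\end{equation}

Let $r_0=\sqrt S\Lambda^{-5}$, which tends to infinity. If $|z|\ge r_0$ and $\tau\le r_0^2$, the point $(1-\tau/2S)z$ lies at distance at least $r_0/4$ from the support of $V$. The integrand in \eqref{eq:M} is then at most $C/r_0^2$. For $\tau>r_0^2$ it is at most $1/4\pi\tau$. So the integral is at most $C\ell$, and \eqref{eq:par2} gives
\[
M_{2S}(z)\le e^{\sv}\big(1+C\ell/\theta+\Lambda\mathbf 1_{\{|z|<r_0\}}\big)\qquad\text{for all }z.
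\]

It remains to bound $\Pi=\mu^{\otimes2}(|y-y'|<r_0)$. Apply \eqref{eq:mix} with $(T,S,s)$ replaced by $(T+S,4S,2S)$. Its left side becomes $Z\mu$, where $Z$ is, given $\F_{T-3S}$, an average of weights of length $2S$. By \eqref{eq:M} and \eqref{eq:neg}, $\E Z^{-2}\le\Lambda^6$. On the right side we have $n_y\le1/2\pi S$ and $\E[w_y(z)w_{y'}(z')]\le\Lambda^2$. Therefore $\E[Z^2\Pi]\le\Lambda^2r_0^2/S=\Lambda^{-8}$. By Cauchy--Schwarz, $\E\sqrt\Pi\le\Lambda^{-1}$, and so
\[
\E\log(1+\Lambda\Pi)\le\E\sqrt{\Lambda\Pi}\le1 .
\]

Inserting these bounds into \eqref{eq:cost} and using \eqref{eq:par2}, we get $F(T)-\E A(0)\ge-\sv/2-C\log\sv$. By Proposition~\ref{pr:critflat}, $\E D=F(T)-\E A(0)-F(s)\ge-C\log\sv$.\qed

\section{Proofs of Theorem~\ref{thm:gff} and Corollary~\ref{co:fixed}}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
Choose $\gamma<\gamma_1<\min(1,\gamma_c)$ and $K\ge1$. Let $r=\eps^{-\gamma}$, $s=Kr^2$ and $S=\eps^{-2\gamma_1}$. Since $\int g=0$, \eqref{eq:decomp} gives
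\[
\frac1\lambda\int h(T,ry)g(y)\dd y=\frac1\lambda\int X_s(ry)g(y)\dd y+\frac1\lambda\int\big(H_s(ry)-H_s(0)+e_s(ry)\big)g(y)\dd y .
\]
By Proposition~\ref{pr:decomp}, the $L^2$ norm of the last term is at most
\[
C_g\Big(\frac1{\lambda\sqrt K}+1\Big)\big(\lambda+\sqrt{s/S}\big)\xrightarrow[\eps\to0]{}\frac{C_g}{\sqrt K},
\]
where $C_g$ does not depend on $K$. By \eqref{eq:scaling} and Theorem~\ref{thm:known}(b), the first term on the right converges in law to a centered Gaussian with variance $\frac{2\pi}{2\pi-\beta^2\gamma}\int_0^K\|P_\tau g\|_{L^2}^2\dd\tau$. Let $K\to\infty$. The theorem follows from $\sqrt{\log\eps^{-1}}=\beta/\lambda$ and
\[
\|g\|_*^2=\frac1{2\pi}\iint g(y)g(y')\log\frac1{|y-y'|}\dd y\dd y'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:fixed}]
(a) The time $\max(t,1)\eps^{-2}$ is subcritical. We use \eqref{eq:decomp} with $s=T$, for which $H_T(x)=\bar h(t,\eps x)$. We have
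\[
\frac{u(T,x)}{U_T(x)}-Z_T(x)=\int f(y)W(T,x;0,y)\dd y,\qquad f(y)=\rho_T(x-y)\Big(\frac{u(0,y)}{U_T(x)}-1\Big).
\]
Here $\int f=0$ and $|f|\le C\rho_T(x-\cdot)$. Hence $|\hat f(k)|\le C\sqrt T|k|$ and $\|f\|_{L^2}^2\le C/T$. Splitting the Fourier integral at $|k|=T^{-1/2}$ shows that $\|f\|_*\le C$. Lemmas~\ref{le:higher} and~\ref{le:neg} and \eqref{eq:log} give $\|e_T(x)\|_2\le C\lambda$. Combined with \eqref{eq:incr}, this yields
\[
\sup_x\big\|h(T,x)-\bar h(t,\eps x)-\log Z_{\eps^{-2}}(x)\big\|_2\le C\lambda .
\]
The first claim now follows from \eqref{eq:unif} and Proposition~\ref{pr:flat} on the interval $[0,1]$. The second follows from \eqref{eq:avg} with $s=r^2=\eps^{-2}$ and from $F(\eps^{-2})\to-\frac12v(1)$.

(b) Take $\gamma_\eps=\gamma_c=1$ in \eqref{eq:par}, so that $S=c_1\eps^{-2}$. Clearly $\E e^{A(0)}\le C$. Fix a probability density $g\in C_c^\infty(\R^2)$. Then $e^{A(0)}\ge cZ$, where $Z=\int e^{h^\eps(t-c_1,y)}g(y)\dd y$ is computed with zero initial height. Theorem~\ref{thm:known}(c) and \eqref{eq:neg} give $\E\log Z\ge-C$. Hence $\E|A(0)|\le C$. Propositions~\ref{pr:critflat} and~\ref{pr:critdecomp} now prove the claim with $h^\eps(t,0)$ in place of $\fh^{\eps,\gamma}(t,0)$. The difference of these two variables is tight by Theorem~\ref{thm:main}(i).
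\end{proof}

\appendix
\section{Proof of Lemma~\ref{le:cond}}\label{ap:cond}
By translation we take $x=0$ and omit it from the notation. All $L^p(\Omega)$ norms in this appendix are conditional on $\F_{T-S}$, so $\mu=\mu_{S,0}$ is fixed. Let $w(z)=W(T,0;T-s,z)$, which is independent of the weights $w_y$. Let $\bar w_y=\int n_yw_y$, so that $\|\bar w_y\|_p\le C$. From \eqref{eq:mix} we get $U_s/U_S=\int\bar w_y\,\mu(\mathrm dy)$ and
\begin{align}
\frac{\nabla U_s}{U_S}&=\iint\frac zs\,n_y(z)w_y(z)\dd z\,\mu(\mathrm dy)=\int\Big(\frac yS\,\bar w_y-\frac\sigma s\int w_y\nabla n_y\Big)\mu(\mathrm dy),\label{eq:A1}\\
\frac{u(T,0)-U_sZ_s}{U_S}&=\int\Big(\int f_yw\Big)\mu(\mathrm dy),\qquad f_y=n_y(w_y-\bar w_y)+\bar w_y(n_y-\rho_s).\label{eq:A2}
\end{align}
Each of $u(T,0)/U_S$, $U_s/U_S$ and $Z_s$ is an average of weights of length at most $S$. By Lemma~\ref{le:neg}, they have bounded conditional negative moments of all orders. By \eqref{eq:log} and H\"older's inequality, it is therefore enough to prove
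\begin{equation}\label{eq:A3}
\sqrt s\,\Big\|\frac{\nabla U_s}{U_S}\Big\|_p+\frac1\lambda\Big\|\frac{u(T,0)-U_sZ_s}{U_S}\Big\|_p\le C\big(\lambda+\sqrt{s/S}\;\Theta\big).
\end{equation}

Since $s/2\le\sigma\le s$, we have $\|\partial_in_y\|_*\le\|n_y\|_{L^2}\le C/\sqrt s$. By Lemma~\ref{le:higher}, the last integrand in \eqref{eq:A1} has $L^p$ norm at most $C(|y|/S+\lambda/\sqrt s)$. Minkowski's inequality then bounds the first term of \eqref{eq:A3}.

For the second term, note that $\int f_y=0$ and that $f_y$ is independent of $w$. Lemma~\ref{le:higher} gives $\|\int f_yw\|_p\le C\lambda\big\|\|f_y\|_*\big\|_p$. By \eqref{eq:A2}, it remains to show that
\begin{equation}\label{eq:A4}
\big\|\|f_y\|_*\big\|_p\le C\Big(\lambda+\frac{\sqrt s\,|y|}S+\frac sS\Big).
\end{equation}
For the second summand of $f_y$ we use
\[
|\hat n_y(k)-\hat\rho_s(k)|\le\Big(\frac{s|y||k|}S+\frac{s^2|k|^2}{2S}\Big)e^{-s|k|^2/4},
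\]
which gives $\|n_y-\rho_s\|_*\le C(\sqrt s\,|y|/S+s/S)$.

The Fourier transform of the first summand at $k$ equals $\int g_kw_y$, where $g_k(z)=n_y(z)(e^{-ik\cdot z}-\hat n_y(k))$. We have $\int g_k=0$ and
\[
|\hat g_k(l)|=\big|e^{-\sigma|k+l|^2/2}-e^{-\sigma(|k|^2+|l|^2)/2}\big| .
\]
Apply Minkowski's inequality in $L^{p/2}$ and Lemma~\ref{le:higher}, and rescale $k$ and $l$ by $\sqrt\sigma$:
\[
\big\|\|n_y(w_y-\bar w_y)\|_*\big\|_p^2\le C\lambda^2\iint\frac{\big|e^{-|k+l|^2/2}-e^{-(|k|^2+|l|^2)/2}\big|^2}{|k|^2|l|^2}\dd k\dd l .
\]
To see that this integral is finite, assume by symmetry that $|k|\le|l|$. If $|k|\le1$, then $|e^{-k\cdot l}-1|\le|k||l|e^{|l|}$, so the integrand is at most $e^{2|l|-|l|^2}$. If $|k|>1$, it is at most $2|k|^{-4}(e^{-|k+l|^2}+e^{-|l|^2})$. Both bounds are integrable on their regions. This proves \eqref{eq:A4}.\qed

\section{Proof of Lemma~\ref{le:block}}\label{ap:block}
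Fix $j$, and let $\tau_0=s_{j+1}$ and $t=(\Lambda-2)\tau_0=|I_j|$. Paths run backwards from time $T$. Let $\nu$ be the law of the path at time $T-\tau_0$ under the polymer measure of $Q_{j+1}$. Since $\E Q_{j+1}^2\le\Lambda$, \eqref{eq:spread} gives
\begin{equation}\label{eq:B1}
\E\int|z|^2\nu(\mathrm dz)\le C\ell\tau_0 .
\end{equation}
Let $\E'$ denote expectation given the noise in $I_{j+1}\cup\dots\cup I_J$. No noise is retained between the times $T-2\tau_0$ and $T-\tau_0$. Therefore, for $m=1,2,3$,
\begin{equation}\label{eq:B2}
\E'(1+\zeta_j)^m=\EE\exp\Big(\lambda^2\sum_{1\le i<k\le m}\int_0^tV(B^i_\tau-B^k_\tau)\dd\tau\Big),
\end{equation}
where the $B^i$ are independent Brownian motions with initial law $\nu*\rho_{\tau_0}$.

\emph{The second moment.} Let $D=B^1-B^2$. Decomposing at the first collision,
\[
\E'\zeta_j^2\ge K\lambda^2\int_0^{t-\tau_0}\EE V(D_\tau)\dd\tau,\qquad K=\inf_{z\in\operatorname{supp}V}\EE\Big[e^{\lambda^2\int_0^{\tau_0}V(D_\tau)\dd\tau}\,\Big|\,D_0=z\Big].
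\]
By $e^{-y}\ge1-y$ and \eqref{eq:B1},
\[
\E\,\EE V(D_\tau)\ge\frac1{4\pi(\tau_0+\tau)}\Big(1-\frac{C\ell\tau_0}{\tau_0+\tau}\Big).
\]
Integrating only over $\ell\tau_0\le\tau_0+\tau\le t$, we find $\E\zeta_j^2\ge K(\ell-C\log\ell)/\Lambda$.

To bound $K$, let $N=\lceil\Lambda^2\rceil$. In the expansion of the exponential, keep the terms with at most $N$ collisions in which every gap is at most $\tau_0/N$. Each collision contributes at least
\[
\inf_{z\in\operatorname{supp}V}\lambda^2\int_1^{\tau_0/N}(\rho_{2\tau}*V)(z)\dd\tau\ge\frac{\log(\tau_0/N)-C}\Lambda\ge1-\frac{\theta_j+4\ell}\Lambda>0 .
\]
Summing the geometric series gives $K\ge(1-e^{-\Lambda})\Lambda/(\theta_j+4\ell)$. The first bound of the lemma follows.

\emph{The third moment.} We organize the expansion by runs of collisions, as in \cite{CSZ19,CZ}. Expand \eqref{eq:B2} with $m=3$ into time-ordered collisions. Since
\[
\E'\zeta_j^3=\E'(1+\zeta_j)^3-3\,\E'(1+\zeta_j)^2+2,
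\]
the quantity $\E'\zeta_j^3$ is the sum of the terms that involve at least two different pairs. Group consecutive collisions of the same pair into maximal runs. There are $n\ge2$ runs, and $3\cdot2^{n-1}$ choices for their pairs. Let $\tau_i$ be the time from the end of run $i-1$ to the start of run $i$, with the convention that run $0$ ends at time $0$.

Fix all collision times, and remove the factors $V$ from the last to the first. There are three cases.
\begin{itemize}
\item A factor that is not the first of its run costs at most $\|\rho_{2\tau}*V\|_\infty$, where $\tau$ is the preceding gap.
\item The first factor of run $i\ge2$ involves the particle that is absent from run $i-1$. The increment of this particle from the end of run $i-2$ to the start of run $i$ is independent of the other particles and of the remaining factors. Its variance is at least $\tau_{i-1}+\tau_i$. So this factor costs at most $1/(2\pi(\tau_{i-1}+\tau_i))$.
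\item The first factor of run $1$ obeys the same bound, because the initial law is $\nu*\rho_{\tau_0}$.
\end{itemize}
Integrating the gaps within a run and summing over their number gives at most $\kappa(t)$. By \eqref{eq:par2}, $\lambda^2\kappa(t)\le4\pi/\theta_j$. Hence
\[
\E'\zeta_j^3\le\sum_{n\ge2}3\cdot2^{n-1}\Big(\frac2{\theta_j}\Big)^n\int_{[0,t]^n}\prod_{i=1}^n\frac{\mathrm d\tau_i}{\tau_{i-1}+\tau_i}.
\]
Insert the factor $(t/\tau_n)^{1/\ell}\ge1$, and integrate $\tau_n,\dots,\tau_1$ in turn using
\[
\int_0^\infty\frac{y^{-1/\ell}}{\tau+y}\dd y=\frac\pi{\sin(\pi/\ell)}\,\tau^{-1/\ell}\le2\ell\,\tau^{-1/\ell}.
\]
The $n$-fold integral is at most $(2\ell)^n(t/\tau_0)^{1/\ell}\le e(2\ell)^n$. Since $\delta_j\le1/16$, we conclude that
\[
\E'\zeta_j^3\le\frac{3e}2\sum_{n\ge2}(8\delta_j)^n\le C\delta_j^2 .
\]
This is the second bound of the lemma.\qed

\begin{thebibliography}{99}

\bibitem{KPZ26} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie and N. Zygouras. The critical 2D KPZ process. arXiv:2610.31614.

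\bibitem{BCT} Q. Berger, F. Caravenna and N. Turchi. Strong disorder for stochastic heat flow and 2D directed polymers. arXiv:2508.02478.

\bibitem{BN} Q. Berger and S. Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707.

\bibitem{BC95} L. Bertini and N. Cancrini. The stochastic heat equation: Feynman--Kac formula and intermittence. \emph{J. Stat. Phys.} 78, 1995.

\bibitem{BC98} L. Bertini and N. Cancrini. The two-dimensional stochastic heat equation: renormalizing a multiplicative noise. \emph{J. Phys. A} 31, 1998.

\bibitem{CCR} F. Caravenna, F. Cottini and M. Rossi. Quasi-critical fluctuations for 2d directed polymers. arXiv:2307.02453.

\bibitem{CSZ17} F. Caravenna, R. Sun and N. Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27, 2017.

\bibitem{CSZ19} F. Caravenna, R. Sun and N. Zygouras. On the moments of the $(2+1)$-dimensional directed polymer and stochastic heat equation in the critical window. \emph{Comm. Math. Phys.} 372, 2019.

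\bibitem{CSZ20} F. Caravenna, R. Sun and N. Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. \emph{Ann. Probab.} 48, 2020.

\bibitem{CSZ23} F. Caravenna, R. Sun and N. Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} 233, 2023.

\bibitem{CSZ25} F. Caravenna, R. Sun and N. Zygouras. Singularity and regularity of the critical 2D stochastic heat flow. Preprint, 2025.

\bibitem{Cha} S. Chatterjee. Weak convergence of directed polymers to deterministic KPZ at high temperature. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.

\bibitem{ChD} S. Chatterjee and A. Dunlap. Constructing a solution of the $(2+1)$-dimensional KPZ equation. \emph{Ann. Probab.} 48, 2020.

\bibitem{Chen} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.

\bibitem{CoD} C. Cosco and A. Donadini. On the central limit theorem for the log-partition function of 2D directed polymers. arXiv:2402.14647.

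\bibitem{CZ} C. Cosco and O. Zeitouni. Moments of partition functions of 2D Gaussian polymers in the weak disorder regime I. \emph{Comm. Math. Phys.} 403, 2023.

\bibitem{Dun} A. Dunlap. Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$. \emph{Nonlinearity} 33, 2020.

\bibitem{DGR} A. Dunlap, C. Graham and L. Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.

\bibitem{DG} A. Dunlap and Y. Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50, 2022.

\bibitem{Gu} Y. Gu. Gaussian fluctuations from the 2D KPZ equation. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8, 2020.

\bibitem{GT} Y. Gu and L.-C. Tsai. Log log fluctuations of the stochastic heat flow. arXiv:2603.03246.

\bibitem{LX} Z. Liu and Z. Xie. Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC. arXiv:2609.12820.

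\bibitem{NN} S. Nakajima and M. Nakashima. Fluctuations of two-dimensional stochastic heat equation and KPZ equation in subcritical regime for general initial conditions. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{NT} T. Nattermann and L.-H. Tang. Kinetic surface roughening. I. The Kardar--Parisi--Zhang equation in the weak-coupling regime. \emph{Phys. Rev. A} 45, 1992.

\bibitem{Tao} R. Tao. Mesoscopic averaging of the two-dimensional KPZ equation. arXiv:2302.06689.

\end{thebibliography}
\end{document}
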